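\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ho}{\mathrm{H}}
\newcommand{\crv}{\mathrm{cr}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\oa}{\overline{\alpha}}

\begin{document}

\title[Resonances, cohomology rings and coefficients]{Resonances of closed geodesics, monogenic cohomology and the choice of coefficients}
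\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The resonance theorem of Hingston and Rademacher says that on a sphere the critical value of a loop homology class is proportional to its degree, up to a bounded error.
We show that a closed simply connected manifold has this property over $\Q$ for every Riemannian metric if and only if its rational cohomology is generated by one element.
The positive half of this result holds over every field, for Finsler metrics, for finite quotients and for paths with general boundary conditions.
We also construct metrics on $\Sp^n$ and $\R P^n$, $n\geq 4$, whose global mean frequency depends on the field.
Hence there is no resonance theorem with integer coefficients. This answers two questions of Hingston.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian or Finsler manifold with free loop space $\Lambda M$.
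The \textit{critical value} $\crv(X)$ of a class $X\in \Ho_\bullet(\Lambda M)$ is the infimum of all $a$ such that $X$ is represented by loops of length less than $a$.
If it is positive, it is the length of a closed geodesic whose index is close to $\deg(X)$.
Hingston and Rademacher \cite[Theorem 1.1]{HR} proved that for every metric on $\Sp^n$, $n\geq 3$, and every field $\K$ there are $\oa,\beta>0$ with
\begin{equation}\label{eq_res}
|\deg(X)-\oa\,\crv(X)|\leq\beta
\end{equation}
for all non-zero homogeneous $X\in\Ho_\bullet(\Lambda\Sp^n;\K)$.
This is the \textit{resonance theorem}, and $\oa=\oa_\K$ is the \textit{global mean frequency}.

Stegemeyer \cite[Theorem D]{St} extended \eqref{eq_res}, with rational coefficients, to the disjoint union of $\Lambda\Sp^n$ and the space of antipodal paths. This gives a resonance theorem for closed geodesics on $\R P^n$. He also raised the question of which other spaces satisfy such a theorem.
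Cieliebak, Oancea and Shelukhin \cite{COS} treat the complex, quaternionic and Cayley projective spaces of dimension greater than two when the characteristic of $\K$ equals the Euler characteristic. They also treat $\Sp^2$ in characteristic other than two and finite quotients with suitable local coefficients, and they allow general Reeb flows.
Chen, Deng and Zhang \cite{CDZ}, following a strategy of \cite{OAI} for spheres, prove resonance over $\mathbb{F}_2$ for Riemannian metrics on all simply connected compact rank one symmetric spaces. They show in addition that null-homologous cycles can be filled with a bounded increase in length.

In this paper we determine the simply connected manifolds for which the rational resonance theorem holds, and we show that the theorem is sensitive to the coefficients.

Call a graded algebra \textit{monogenic} if it is generated by one element.
For a compact polyhedron $N$ and a map $\phi\colon N\to M\times M$ let $P_\phi M$ be the space of pairs $(z,\gamma)$, where $z\in N$ and $\gamma$ is a path with $(\gamma(0),\gamma(1))=\phi(z)$.
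The free loop space, the based loop space and the path spaces $P_fM$ of \cite{St} are of this form.

\begin{TheoremA}[Theorem \ref{thm_based} and Lemma \ref{lem_formal}]
Let $M$ be a closed connected manifold of dimension $n\geq2$ with finite fundamental group and let $\K$ be a field such that $\Ho^\bullet(\widetilde M;\K)$ is monogenic.
For every Finsler metric on $M$ there is an $\oa>0$ such that for every $\phi$ there is a $\beta>0$ with the following properties.
\begin{enumerate}
\item Inequality \eqref{eq_res} holds for all non-zero homogeneous homology and cohomology classes of $P_\phi M$ with coefficients in $\K$.
\item A cycle of paths of length less than $a$ which bounds in $P_\phi M$ bounds a chain of paths of length less than $a+\beta$.
\end{enumerate}
\end{TheoremA}

Theorem D of \cite{St} is a special case.
Examples not covered by the results quoted above are $\mathbb{C}P^m$, $m\geq2$, and $SU(3)/SO(3)$ with rational coefficients.
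The proof has the same scheme as the one in \cite{OAI,CDZ}: a square of cutting parameters reduces the problem to bounded degree, and a Mayer--Vietoris argument passes from based loops to other path spaces.
We carry this out using nothing about $\widetilde M$ but its cohomology ring.

Our main result is that in characteristic zero the hypothesis of Theorem A is necessary.

\begin{TheoremB}[Theorem \ref{thm_converse}]
A closed simply connected manifold $M$ of positive dimension satisfies the resonance theorem on $\Ho_\bullet(\Lambda M;\Q)$ for every Riemannian metric if and only if $\Ho^\bullet(M;\Q)$ is monogenic.
If it is not monogenic, then for some metric the quotient $\crv(X)/\deg(X)$ has no limit as $\deg(X)\to\infty$.
\end{TheoremB}

Next we turn to the coefficients.
Hingston asked whether $\oa_\K$ can depend on $\K$, and whether there are a metric on a sphere and an integral class $X$ with $0<\crv(mX)<\crv(X)$ for some $m$; see \cite[Question 3.2.1 and the discussion following it]{BM}.
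Chambers and Liokumovich \cite{CL} gave a partial negative answer to the second question on $\Sp^2$. Kawamoto and Shelukhin \cite{KS} answered an analogue in Hamiltonian Floer theory positively.
We show that both questions have a positive answer in their original setting.

\begin{TheoremC}[Theorem \ref{thm_field} and Corollary \ref{cor_integral}]
Let $p$ be a prime and let $M$ be a closed manifold covered by $\Sp^n$, $n\geq4$.
There is a Riemannian metric on $M$ with $\oa_{\Fp}<\oa_\K$ for all fields $\K$ of characteristic different from $p$.
For $M=\Sp^n$ there are a $c>0$ and classes $X\in\Ho_\bullet(\Lambda \Sp^n;\Z)$ of arbitrarily large degree, each with a multiple $mX$ such that
$$0<\crv(mX)\leq(1-c)\,\crv(X).$$
In particular the resonance theorem is false over $\Z$.
\end{TheoremC}

We do not prove the converse of Theorem A in positive characteristic or for manifolds that are not simply connected.
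Nor do we decide whether Theorem C holds for $n=2,3$, or for the class of degree $n-1$ singled out in \cite[Section 3]{HR}.

\medskip
Theorem A is proved in Section \ref{sec_res}.
In Section \ref{sec_field} we bound critical values from below by means of linking numbers and deduce Theorem C.
Section \ref{sec_converse} combines this bound with rational homotopy theory to prove Theorem B.

\section{A resonance theorem for manifolds with monogenic cohomology}\label{sec_res}

In this section we reduce Theorem A to the based loop space and then prove it there.

Paths are of class $H^1$, and continuous families of paths are approximated by smooth or broken geodesic ones when necessary.
We write $\gamma*\sigma$ for concatenation, $\overline\gamma$ for the reversed path and $\ell$ for the length.
If $\cX$ is a space of paths we set $\cX^{<a}=\{\ell<a\}$.
The critical value of a cohomology class is the supremum of all $a$ such that it vanishes on $\cX^{<a}$.
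By reparametrization, the square root of the energy, used in \cite{HR,St}, gives the same critical values as $\ell$.
Coefficients are in $\K$. The letter $C$ denotes constants which may change from line to line but never depend on a degree or a level.

\subsection{Uniform resonance}

\begin{definition}
A space of paths $\cX$ is \textit{uniformly resonant with slope} $\nu>0$ if there is a $C$ such that
\begin{align*}
\Ho_k(\cX^{<a-C})&\to\Ho_k(\cX^{<a}) &&\text{is zero whenever } a\leq\nu k,\\
\Ho_k(\cX,\cX^{<a})&\to\Ho_k(\cX,\cX^{<a+C}) &&\text{is zero whenever } a\geq\nu k.
\end{align*}
\end{definition}

At the cost of increasing $C$, the threshold $\nu k$ may be shifted by any fixed amount.
Hence uniform resonance is invariant under homotopy equivalences for which the maps and the homotopies increase length by at most a constant. We call these \textit{bounded equivalences}.

\begin{lemma}\label{lem_formal}
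\begin{enumerate}
\item A space $\cX$ is uniformly resonant with slope $\nu$ if and only if it has the two properties in Theorem A with $\oa=1/\nu$.
\item Let $\pi_1(M)$ be finite. If $\Omega\widetilde M$ is uniformly resonant with slope $\nu$, then so is every $P_\phi M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\cX$ be uniformly resonant. The case $a=\nu k$ shows that $\Ho_k(\cX^{<a})\to\Ho_k(\cX)$ is zero for $a\leq\nu k-C$ and onto for $a\geq \nu k+C$. This gives the first property.
Let $b\in\Ho_k(\cX^{<a})$ vanish in $\cX$.
If $a+C\leq\nu k$, then $b$ vanishes at level $a+C$.
Otherwise, at level $a+C+\nu$ it is the boundary of a relative class of degree $k+1$, which vanishes at level $a+2C+\nu$.

Conversely, assume the two properties. A class of degree $k$ at a level well below $\nu k$ vanishes in $\cX$, and hence at a boundedly higher level.
A class in $\Ho_k(\cX,\cX^{<a})$ comes from $\Ho_k(\cX)$ at a boundedly higher level, and hence vanishes there if $a$ is well above $\nu k$.

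(2) Cover $N$ by the open stars of a fine triangulation.
A non-empty intersection $U$ of stars is contractible, and both components of $\phi$ map it into small convex balls.
Adding short geodesics at the ends gives a bounded equivalence between $P_\phi M|_U$ and a space of paths with fixed endpoints. The latter is boundedly equivalent to finitely many copies of $\Omega\widetilde M$.

By induction it remains to show that uniform resonance passes from the restrictions to open sets $U$, $U'$ and $U\cap U'$ to the restriction to $U\cup U'$.
Take an absolute or a relative class over $U\cup U'$ in the relevant range.
Its Mayer--Vietoris boundary vanishes after a bounded increase of the level.
The class is then a sum of classes over $U$ and $U'$, and these vanish after a second bounded increase.
\end{proof}

For the rest of this section $M$ is simply connected.
Fix points $p\neq q$. Let $\Omega_p,\Omega_q$ be the based loop spaces, and let $P$ and $P'$ be the spaces of paths from $p$ to $q$ and from $q$ to $p$. These four spaces are boundedly equivalent.

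\begin{lemma}\label{lem_fixed}
For each $j$ there is a $C_j$ such that $\Ho_j(P,P^{<s})\to\Ho_j(P,P^{<s+C_j})$ is zero for all $s\geq0$.
\end{lemma}
\begin{proof}
We use the theorem of Calder and Siegel \cite{CS}: if a closed Riemannian manifold has finite fundamental group, then homotopic maps to it from a finite complex $Z$ are joined by a homotopy whose tracks have length bounded in terms of the manifold and $\dim Z$ alone.
The Finsler case follows by comparison with a Riemannian metric.

Let a relative cycle be carried by a family $\gamma_z$, $z\in Z$, with $\dim Z=j$.
The map $(z,t)\mapsto\gamma_z(t)$ is defined on the cone over $Z$, so it is null-homotopic.
We obtain a family of paths $\sigma_{z,t}$ of bounded length from $p$ to $\gamma_z(t)$ such that $\sigma_{z,0}=\sigma$ does not depend on $z$.
First deform $\gamma_z$ to $\overline\sigma*\sigma*\gamma_z$, and then follow the homotopy $\overline\sigma*\sigma_{z,t}*\gamma_z|_{[t,1]}$.
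Lengths increase by a bounded amount, and the final paths have bounded length.
\end{proof}

\subsection{Cutting based loops}

Filter $P\times P'$ by the sum of the lengths. Filter $\mathrm{C}_\bullet(P)\otimes\mathrm{C}_\bullet(P')$ by assigning to a tensor of two simplices the sum of the maximal lengths on them.
A sublevel set of $P\times P'$ is a union of products of open sublevel sets.
By subdivision and the Eilenberg--Zilber theorem, the two filtrations therefore have the same homology.

Let $\tau$ be the Thom class of the diagonal of $M$, supported in a tubular neighborhood $U$ that does not contain $(p,q)$. For $(x,x')\in U$ let $[x,x']$ be the short geodesic of an auxiliary Riemannian metric.
Given a cycle $R$ in $\Omega_p^{<r}$, cap $R\times[0,1]$ with the pullback of $\tau$ under $(\rho,s)\mapsto(\rho(s),q)$ and apply the map
$$(\rho,s)\mapsto\big(\rho|_{[0,s]}*[\rho(s),q],\ [q,\rho(s)]*\rho|_{[s,1]}\big).$$
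The result is a class $\vee R$ in $(P\times P')^{<r+C}$ of degree $|R|+1-n$. It is the based Goresky--Hingston coproduct \cite{GH}, with the cut made at $q$.
We represent it by a cycle $\sum R'\otimes R''$.
Similarly, cutting a cycle $b$ in $\Omega_q^{<a}$ at $p$ gives a cycle $\sum b'\otimes b''$ in $\mathrm{C}_\bullet(P')\otimes\mathrm{C}_\bullet(P)$.

The next lemma is a version of the cut square of \cite{OAI,CDZ}. The operation on the square is the one underlying the double bracket of Massuyeau and Turaev \cite{MT}.

\begin{lemma}\label{lem_square}
With Koszul signs and suitable overall signs for the four sums,
$$\sum\pm R'b\otimes R''+\sum\pm R'\otimes bR''+\sum\pm b''\otimes b'R+\sum\pm Rb''\otimes b'$$
is a boundary at level less than $a+r+C$.
\end{lemma}
\begin{proof}
Map $\Omega_p^{<r}\times\Omega_q^{<a}\times[0,1]^2$ to $M\times M$ by $(\rho,\gamma,s,t)\mapsto(\rho(s),\gamma(t))$.
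On the preimage of $U$ define a map to $(P\times P')^{<a+r+C}$ by
$$(\rho,\gamma,s,t)\mapsto\big(\rho|_{[0,s]}*[\rho(s),\gamma(t)]*\gamma|_{[t,1]},\ \gamma|_{[0,t]}*[\gamma(t),\rho(s)]*\rho|_{[s,1]}\big).$$
The cycle $R\times b\times\partial[0,1]^2$ is a boundary. Hence capping it with the pullback of $\tau$ and applying this map gives the zero class.
The corners of the square are sent to $(p,q)\notin U$, so the result is a sum of four classes, one for each side.
Up to reparametrization, the sides $t=0$, $t=1$, $s=0$ and $s=1$ give the four sums in the stated order.
\end{proof}

\subsection{Resonance of the based loop space}

Now let $\Ho^\bullet(M)=\K[u]/(u^{m+1})$ with $|u|=d$, and set $\lambda=n+d-2$.

\begin{lemma}\label{lem_algebra}
There are classes $x,y\in\Ho_\bullet(\Omega_p)$ of degrees $d-1$ and $\lambda$ such that the products $y^i$ and $xy^i$, $i\geq0$, form a basis. Put $c_i=\crv(y^i)$.
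\begin{enumerate}
\item We have $c_{i+j}\leq c_i+c_j$ and $c_{i+1}-C\leq\crv(xy^i)\leq c_i+C$.
\item If $R$ represents $y^{i+1}$, then the projection of $\vee R$ to $\Ho_{i\lambda+d-1}(P)$ is non-zero.
\end{enumerate}
\end{lemma}
\begin{proof}
The cobar spectral sequence is a spectral sequence of algebras from $\mathrm{Ext}_{\Ho^\bullet(M)}(\K,\K)$ to $\Ho_\bullet(\Omega_p)$.
The Ext algebra has a basis as stated, with $x$ and $y$ of word length one and two.
The degree increases with the word length, whereas differentials lower the degree and raise the word length. So the sequence collapses.

(1) Critical values are subadditive under concatenation. This gives all the inequalities except the lower bound for $\crv(xy^i)$.
If $m=1$ we may take $y=x^2$, and the lower bound follows too.
If $m\geq2$, the cohomology class dual to $x$ is primitive, so capping with it is a derivation.
This derivation kills $y$, since $\Ho_{n-1}(\Omega_p)=0$, and so it maps $xy^i$ to $\pm y^i$.
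Thus $\crv(xy^i)\geq c_i\geq c_{i+1}-c_1$.

(2) Let $E$ be the contractible space of paths starting at $p$, and let $E'\subset E$ consist of those not ending at $q$.
The family $(\rho,s)\mapsto\rho|_{[0,s]}$ turns $R$ into a class in $\Ho_{\bullet}(E,E')$.
Its image under the Thom isomorphism $\Ho_\bullet(E,E')\cong\Ho_{\bullet-n}(P)$ is the projection of $\vee R$, and its boundary is the image of $R$ in $\Ho_\bullet(E')$.
We show that this image is non-zero.
In the Serre spectral sequence of $E'\to M\smallsetminus\{q\}$, a differential hitting $y^{i+1}$ would start in base degree $s$ with $2\leq s\leq n-d$.
Its fiber degree $(i+1)\lambda+1-s$ lies strictly between $i\lambda+d-1$ and $(i+1)\lambda$, and there the fiber has no homology.
\end{proof}

\begin{theorem}\label{thm_based}
If $M$ is simply connected and $\Ho^\bullet(M;\K)$ is monogenic, then the based loop space of $M$ is uniformly resonant for every Finsler metric.
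\end{theorem}
\begin{proof}
Fix $i$ and put $N=i\lambda+d-1$.
Let $R$ represent $y^{i+1}$ in $\Omega_p^{<r}$, where $r=c_{i+1}+1$.
The group $\Ho_N(P)$ is one-dimensional. By Lemma \ref{lem_algebra}(1) a generator of $\Ho^N(P)$ is therefore represented by a cocycle $\omega$ that vanishes on $P^{<c}$ for some $c\geq r-C$.
The chain map $\omega\otimes\mathrm{id}$ lowers the filtration by $c$.
Hence $e=\sum\omega(R')R''$ is a $0$-chain in $(P')^{<C}$. Its augmentation is non-zero by Lemma \ref{lem_algebra}(2).

Let $b$ be a cycle of degree $k\leq N$ in $\Omega_q^{<a}$ and apply $\omega\otimes\mathrm{id}$ to Lemma \ref{lem_square}.
The last two sums disappear, since $|b''|<N<|R|$. We find that
\begin{equation}\label{eq_key}
b\,e\quad\text{is homologous to}\quad\sum\pm\,\omega(R'b)\,R''\quad\text{in }(P')^{<a+C}.
\end{equation}

First let $b$ correspond to $y^j$ with $j\leq i$.
Then $be$ is non-zero in $\Ho_\bullet(P')$, so $\vee R$ has a non-zero component in $\Ho_{N-j\lambda}(P)\otimes\Ho_{j\lambda}(P')$.
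Evaluate it on a tensor product of two cocycles which vanish below their critical values. This gives $\crv(xy^{i-j})+c_j\leq c_{i+1}+C$.
With Lemma \ref{lem_algebra}(1) we obtain
$$c_i+c_j-C\leq c_{i+j}\leq c_i+c_j\qquad\text{for all } i,j\geq1.$$
By Fekete's lemma $|c_i-\mu i|\leq C$ for some $\mu\geq 0$.
Each sublevel set can be deformed into a finite-dimensional space of broken geodesics, so $c_i\to\infty$ and $\mu>0$.
This proves the first property of Theorem A with $\oa=\lambda/\mu$.

Now let $b$ be null-homologous in $\Omega_q$ and choose $i$ with $0\leq N-k<\lambda$.
The cochain $\theta(\sigma)=\omega(\sigma b)$ on $P$ is exact, has degree less than $\lambda$ and vanishes on $P^{<c-a}$.
We can write $\theta=\delta\eta$ with $\eta$ vanishing on $P^{<c-a-C}$.
Indeed, for $c-a\geq C$ this is the dual of Lemma \ref{lem_fixed}, and for $c-a<C$ the condition is empty.
The right-hand side of \eqref{eq_key} is then the boundary of $\sum\pm\eta(R')R''$. This chain lies below the level $r-(c-a)+C$, hence below $a+C$.

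So $be$ bounds in $(P')^{<a+C}$.
By Lemma \ref{lem_fixed} with $j=1$, the chain $e$ is homologous at a bounded level to a non-zero multiple of one fixed path $\sigma$.
Thus $b\sigma\overline\sigma$, and therefore $b$, bounds in $\Omega_q^{<a+C}$.
Lemma \ref{lem_formal}(1) completes the proof.
\end{proof}

Theorem A follows from Theorem \ref{thm_based} and Lemma \ref{lem_formal}.

\section{Linking numbers and the choice of coefficients}\label{sec_field}

In this section we prove Theorem C.
Write $\Sp^n=\R^n\cup\{\infty\}$ with base point $\infty$.
The Pontryagin ring of $\Omega\Sp^n$ is polynomial on the class $x$ of degree $n-1$ given by the family of vertical lines.
By Theorem A, for every metric on $\Sp^n$ we have
\begin{equation}\label{eq_limit}
\frac{n-1}{\oa_\K}=\lim_{k\to\infty}\frac{\crv_\K(x^k)}{k}\leq\crv_\K(x).
\end{equation}

\subsection{A lower bound for critical values}

The cocycles in the next lemma are singular versions of Chen's iterated integrals.

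\begin{lemma}\label{lem_link}
Let $Z_1,Z_2\subset\R^n$ be disjoint compact polyhedra. Suppose that they carry $\K$-cycles of positive dimensions $n_1,n_2$ with $n_1+n_2=n-1$ and with linking number $L\in\K$.
Let $\Omega'\subset\Omega\Sp^n$ be the open set of loops which do not visit $Z_1,Z_2,\dots,Z_1,Z_2$ \textup{(}$2k$ terms\textup{)} in this order.
Then there is a class $\omega_k\in\Ho^{k(n-1)}(\Omega\Sp^n,\Omega')$ with $\omega_k(x^k)=\pm L^k$.
\end{lemma}
\begin{proof}
Let $u_i\in\Ho^{n-n_i}(\Sp^n,\Sp^n\smallsetminus Z_i)$ be dual to the given cycles, and let $\Delta^{2k}=\{0\leq t_1\leq\dots\leq t_{2k}\leq1\}$.
The evaluation map $\Omega\Sp^n\times\Delta^{2k}\to(\Sp^n)^{2k}$ sends $\Omega'\times\Delta^{2k}$ and $\Omega\Sp^n\times\partial\Delta^{2k}$ to the complement of $(Z_1\times Z_2)^k$.
Define $\omega_k$ as the slant product of the pullback of $(u_1\times u_2)^{\times k}$ with $[\Delta^{2k}]$.

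The number $\omega_1(x)$ counts, with signs and multiplicities, the vertical lines that meet the first cycle below the second. So it equals $\pm L$.
Represent $x^k$ by concatenations of $k$ vertical lines, and cut $\Delta^{2k}$ along the walls where some $t_i$ is one of the junction times.
The walls are also sent to the complement of $(Z_1\times Z_2)^k$.
The pieces are products $\Delta^{r_1}\times\dots\times\Delta^{r_k}$, and each contributes a product of $k$ numbers.
The $l$-th number vanishes unless the corresponding $r_l$ consecutive terms of the sequence $n_2,n_1,n_2,n_1,\dots$ add up to $n-1$, that is, unless $r_l=2$.
Hence $\omega_k(x^k)=\pm\omega_1(x)^k$.
\end{proof}

For a function $f$ let $\ell_f(\gamma)$ be the total variation of $f\circ\gamma$.
On a fixed compact family of paths, the length for the metric $df^2+\epsilon g_0$ tends uniformly to $\ell_f$ as $\epsilon\to0$.
We call a smooth function on a cylinder $\D^r\times[-1,1]$ a \textit{bump} if it is supported in the interior and has the form $f_1(u)f_2(s)$, where $f_1,f_2$ take values in $[0,1]$ and $f_2$ increases to $f_2(0)=1$ and then decreases.
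A bump has variation at most $2$ on every vertical segment.

\subsection{A metric which singles out a prime}

\begin{theorem}\label{thm_field}
Let $M$ be a closed manifold covered by $\Sp^n$, $n\geq4$, and let $p$ be a prime.
There is a Riemannian metric on $M$ with $\oa_{\Fp}<\oa_\K$ for all fields $\K$ of characteristic different from $p$.
\end{theorem}
\begin{proof}
\textit{Step 1: two linked cycles.}
In a small ball $D\cong\R^n$ in $M$ take a round sphere $Z_1=\Sp^{n-3}$ with a standard tubular neighborhood $N=\Sp^{n-3}\times\D^2\times[-1,1]$, the last coordinate being radial.
The push-off $\iota(z)=(z,0,-1)$ is null-homotopic in $D\smallsetminus\mathrm{int}\,N$.
Let $\pi\colon\Sp^{n-3}\to\Sp^{n-3}$ have degree $p$ and let $A=\Sp^{n-3}\cup_\pi e^{n-2}$.
Extend $\iota$ to a piecewise linear map $h\colon A\to D$ in general position which sends the open cell to $D\smallsetminus N$.

The set $\Sigma\subset A$ where $h$ fails to be injective lies in a subpolyhedron of dimension at most $2(n-2)-n=n-4$, and we replace $\Sigma$ by its closure.
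Then $\Ho_{n-3}(A;\Fp)$ injects into $\Ho_{n-3}(A,\Sigma;\Fp)\cong\Ho_{n-3}(h(A),h(\Sigma);\Fp)$, and hence into $\Ho_{n-3}(h(A);\Fp)$.
The set $Y=h(A)\cup N$ deformation retracts to $h(A)$, so $[Z_1]\neq0$ in $\Ho_{n-3}(Y;\Fp)$.
By Alexander duality there is a two-dimensional polyhedron $Z_2\subset D\smallsetminus Y$ carrying an $\Fp$-cycle whose linking number with $Z_1$ is non-zero.

Let $N_i$ be the lifts of $N$ to $\Sp^n$ and put $W=\Sp^n\smallsetminus\bigcup_i\mathrm{int}\,N_i$. We take the base point outside the lifts of $D$.
The map $\iota\circ\pi$ is null-homotopic in $h(A)$. So for each $i$ there is a family of paths $\rho_{i,z}$ in $W$, $z\in\Sp^{n-3}$, from the base point to the lift of $\iota(\pi(z))$, which avoids all lifts of $Z_2$.

Let $f_1$ be a bump on $N$, independent of the first factor and equal to $1$ on $Z_1$.
Let $f_2\colon M\to[0,1]$ be equal to $1$ on $Z_2$ and vanish near $N$ and near the projections of all $\rho_{i,z}$.
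We use the same letters for the lifted functions.

\textit{Step 2: a short representative of $px$.}
For $u\in\D^2$ let $\sigma_u$ be the following loop in $\D^2\times[-1,1]$. It runs from $(0,-1)$ to $(u,-1)$, vertically to $(u,1)$, on to $(0,1)$, and back to $(0,-1)$ along a fixed path in the boundary.
Define
$$G_i(z,u)=\rho_{i,z}*(\pi(z),\sigma_u)*\overline{\rho_{i,z}},\qquad (z,u)\in\Sp^{n-3}\times\D^2,$$
with the middle piece in $N_i$.
This is an integral $(n-1)$-chain of loops with $\ell_{f_1}\leq2$ and $\ell_{f_2}=0$. It sweeps out $N_i$ with degree $p$, and its boundary lies in $\Omega W$.
The homology suspension of $\sum_i\partial G_i$ is $p\sum_i[\partial N_i]=0\in\Ho_{n-1}(W;\Z)$.

The space $W$ is simply connected, and its reduced homology is free and lies in degrees $2$ and $n-1$. The meridians of the $N_i$ form a basis in degree $2$.
The Adams--Hilton model \cite{AH} of $\Omega W$ is therefore free on generators $\beta_i$ of degree one, which correspond to the meridians, and on generators of degree $n-2$.
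The homology suspension is the projection to the linear part.
So $\sum_i\partial G_i$ is homologous in $\Omega W$ to a polynomial in the $\beta_i$.

We can represent $\beta_i$ by the boundary of $z_i=G_i(z_0,\cdot)$, where $z_0$ is fixed.
A monomial $\beta_{i_1}\beta_{i_2}\cdots\beta_{i_{n-2}}$ is then the boundary of $z_{i_1}\beta_{i_2}\cdots\beta_{i_{n-2}}$, on which $\ell_{f_1}\leq2$ and $\ell_{f_2}=0$.
Hence $\sum_iG_i$ becomes a cycle after adding such products and one chain in $\Omega W$.
On this last chain $\ell_{f_1}=0$, and $\ell_{f_2}\leq J$ for some $J>0$.
The cycle sweeps over a generic point of $N_1$ with degree $p$, so it represents $\pm px$.

\textit{Step 3: the metric.}
Put $t=2/J$ and $f=f_1-tf_2$, and consider the metric $df^2+\epsilon g_0$ on $M$, where $g_0$ is any Riemannian metric.
On the cycle of Step 2 we have $\ell_f\leq2$.
So for small $\epsilon$ we get $\crv_\K(x)\leq2+t$ whenever $p\neq0$ in $\K$.
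On the other hand the lifts of $Z_1$ and $Z_2$ have distance at least $1+t$.
Lemma \ref{lem_link} gives $\crv_{\Fp}(x^k)\geq(2k-1)(1+t)$.
By \eqref{eq_limit},
$$\frac{n-1}{\oa_\K}\leq2+t<2+2t\leq\frac{n-1}{\oa_{\Fp}}.$$
By Lemma \ref{lem_formal}(2), $M$ and its universal cover have the same global mean frequencies.
\end{proof}

\begin{cor}\label{cor_integral}
For the above metric on $\Sp^n$ there are a $c>0$ and integral classes $X$ of arbitrarily large degree, each with a multiple satisfying $0<\crv(mX)\leq(1-c)\,\crv(X)$.
\end{cor}
\begin{proof}
The rational homology of $\Lambda\Sp^n$ is non-zero in infinitely many degrees.
In such a degree $k$ choose an integral class $X$ which is primitive modulo torsion.
Its reduction modulo $p$ is non-zero, so $\crv_\Z(X)\geq k/\oa_{\Fp}-C$.
Clearing denominators and killing torsion, we find an $m\geq1$ with $\crv_\Q(X)\leq\crv_\Z(mX)\leq\crv_\Q(X)+1$.
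Thus $|\crv_\Z(mX)-k/\oa_\Q|\leq C$, and the claim follows from $\oa_{\Fp}<\oa_\Q$.
\end{proof}

\section{The converse of the resonance theorem}\label{sec_converse}

In this section coefficients are rational, and $M$ is a closed simply connected $n$-manifold whose cohomology $H=\Ho^\bullet(M)$ is not monogenic.
Together with Theorem A, the following result gives Theorem B.

\begin{theorem}\label{thm_converse}
There is a Riemannian metric on $M$ such that
\begin{equation}\label{eq_gap}
\liminf_{\deg(X)\to\infty}\frac{\crv(X)}{\deg(X)}<\limsup_{\deg(X)\to\infty}\frac{\crv(X)}{\deg(X)},
\end{equation}
where $X$ runs through the non-zero homogeneous classes in $\Ho_\bullet(\Lambda M)$.
\end{theorem}

The idea is to shrink a subcomplex of $M$ which contains one family of loop homology classes but not another.
One case will remain, and for it we pull back a metric from a sphere.

\subsection{Odd generators and complexes of small dimension}

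We refer to \cite{FHT} for rational homotopy theory.
Let $(\wedge V,d)$ be the minimal model of $M$.
We use the following results of Vigu\'e-Poirrier and Sullivan \cite{VS}.
Since $H$ is not monogenic, $\dim V^{\mathrm{odd}}\geq2$.
A model of $\Lambda M$ is $B=\wedge V\otimes\wedge\overline V$, where $u\mapsto\overline u$ is extended to a derivation of degree $-1$ and $d\overline u=-\overline{du}$.
Restriction to $\Omega M$ is the projection to $\wedge\overline V=\Ho^\bullet(\Omega M)$, and this identification is natural in $M$.
If $\alpha\in\pi_\bullet(M)$ has adjoint $\widehat\alpha\in\Ho_{\bullet-1}(\Omega M)$, then $\langle\overline u,\widehat\alpha\rangle=\pm\langle u,\alpha\rangle$.

Let $u$ be an odd indecomposable element and let $a_1,\dots,a_s$ be distinct even generators.
Choose $\alpha,\alpha_i\in\pi_\bullet(M)$ such that $\langle u,\alpha\rangle\neq0$, and such that $\langle a_i,\alpha_l\rangle\neq0$ exactly if $i=l$. Then
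\begin{equation}\label{eq_pairing}
\langle\overline a_1\cdots\overline a_s\,\overline u^{\,k},\ \widehat\alpha_1\cdots\widehat\alpha_s\,\widehat\alpha^k\rangle\neq0
\end{equation}
on $\Omega M$. Indeed, we evaluate a product of $s+k$ classes of positive degree on a product of $s+k$ spheres, so only their restrictions to the single spheres matter.

Let $\cP\subset\wedge V$ be the polynomial algebra on the closed even generators.
We call an odd indecomposable element $u\in\wedge V$ \textit{pure} if $du\in\cP$.
If $a_1,\dots,a_s$ are the variables occurring in $du$, then $\overline a_1\cdots\overline a_s\,\overline u^{\,k}$ is a cocycle in $B$; these classes appear in \cite{VS}.
We say that a map $j\colon K\to M$ from a simply connected complex \textit{carries} $u$ if $u$ pairs non-trivially with $j_*\pi_\bullet(K)$.
Equivalently, the image of $u$ in the minimal model of $K$ is indecomposable.

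\begin{prop}\label{prop_generators}
There are a finite simply connected complex $K$ with $\dim K\leq n/2$, a map $j\colon K\to M$, a pure element $v$ carried by $j$, and an odd indecomposable element $w$ not carried by $j$, such that one of the following holds.
\begin{enumerate}
\item[(a)] The element $w$ is pure.
\item[(b)] We have $dv=0$, $|v|\leq n/2$ and $|v|<|w|$. The generators of degree less than $|w|$ are $v$ and even generators $a_1,\dots,a_s$, and $dw\in\Q[a_1,\dots,a_s]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $v_1,v_2$ be the first two odd generators in the order of degree, and put $q=|v_1|$. Let $a_1,\dots,a_s$ be the even generators of degree less than $|v_2|$.
By parity, $dv_1$ and $dv_2$ are polynomials in the $a_i$, and $da_i=v_1\theta_i$ for polynomials $\theta_i$ in the $a_l$.
The element $v_1$ is pure.
If $|v_2|=q$, all $\theta_i$ vanish for degree reasons.
If $dv_1\neq0$, they vanish because $0=d^2a_i=(dv_1)\theta_i$.
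So either $v_2$ is pure, or $dv_1=0$ and $|v_2|>q$.

If $q\leq n/2$, take $v=v_1$, $w=v_2$ and $K=\Sp^q$, with a map $j$ that pairs non-trivially with $v_1$ and trivially with $v_2$.

Now let $q>n/2$.
Then all generators of degree at most $n/2$ are even and closed, and $\cP\to H$ is bijective in these degrees. Let $J$ be its kernel.
Call a monomial of $\cP$ \textit{critical} if its degree exceeds $n/2$ while all its proper divisors have degree at most $n/2$.

We claim that a critical monomial occurs in some element of $J$.
Let $a$ be a generator of least degree. We have $|a|\leq n/2$, since $M$ is not a rational sphere.
Every monomial with degree in $(n/2,\,n/2+|a|]$ is critical, so we may assume that $J$ vanishes in these degrees.
Then multiplication by $a$ is injective on $H^{\leq n/2}$. By Poincar\'e duality, every class of degree at least $n/2$ is divisible by $a$.
Hence $H$ is generated in degrees at most $n/2$, and there is a second generator $a'$ with $|a'|\leq n/2$.
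The critical power of $a'$ is congruent modulo $J$ to a multiple of $a$. This proves the claim.

Among the critical monomials occurring in elements of $J$ choose one, $m$, with the fewest variables. It is decomposable, by minimality of the model.
Let $\cP_m$ be the polynomial algebra on the variables of $m$. Let $A=\cP_m/I_m$ be the quotient spanned by the proper divisors of $m$.
The minimal generators of the monomial ideal $I_m$ are $m$ and, if $m=\prod b_i^{m_i}$ has at least two variables, the powers $b_i^{m_i+1}$.
These powers occur in no element of $J$. Otherwise they would have degree greater than $n/2$, and so they would be critical monomials in one variable.

Sending all other generators to zero defines a morphism $\wedge V\to A$, because $A$ vanishes above degree $n/2$.
It is realized by a map $j\colon K\to M$ from a finite simply connected complex of dimension at most $n/2$. To see this, pull back the corresponding map of rational spaces to $M$, pass to the universal cover, and take a cellular model with one cell for each basis element of $A$ \cite[\S9]{FHT}.

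The minimal model of $A$ contains $\cP_m$ and a space $Z$ of odd generators with $d\colon Z\cong I_m/\cP_m^+I_m$.
Let $u\in\wedge V$ be odd with $du\in\cP$, so that $du\in J$.
Its image $u'$ in the model of $A$ has $du'\in I_m$, so $u'$ differs from an element of $\cP_m\otimes Z$ by an odd cocycle.
As $A$ is evenly graded, this cocycle is exact and hence decomposable.
Therefore $u'$ is indecomposable if and only if $du'\notin\cP_m^+I_m$. By the previous paragraphs this holds if and only if $m$ occurs in $du$.

Choose $v$ such that $dv\in J$ contains $m$. Then $v$ is indecomposable, pure and carried by $j$.
If $dv_1=0$, put $w=v_1$.
Otherwise $v_1$ and $v_2$ are pure, and we let $w$ be a non-zero homogeneous combination of them whose differential does not contain $m$.
In both cases (a) holds.
\end{proof}

\subsection{Shrinking a subcomplex}

Let $j\colon K\to M$ be as in Proposition \ref{prop_generators}.
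In general position $j$ is an embedding apart from finitely many double points. Its image $K'$ is thus homotopy equivalent to a wedge of $K$ and circles.
As $M$ is simply connected, the inclusion of an open regular neighborhood $U$ of $K'$ factors through $j$ up to homotopy.

Fix a metric $g_0$ and let $r$ be the distance from $K'$.
Choose $\delta>0$ such that $\{r<6\delta\}\subset U$ and such that balls of radius at most $3\delta$ are convex.
Let $\chi\colon M\to[0,1]$ be smooth, zero near $K'$ and equal to $1$ on $\{r\geq\delta\}$.
Put $\ell_0(\gamma)=\int\chi(\gamma)|\dot\gamma|$.

\begin{lemma}\label{lem_cover}
For each integer $l\geq 1$ the set $\{\ell_0<l\delta\}\subset\Lambda M$ is covered by $nl+1$ open sets whose inclusions into $\Lambda M$ factor through $\Omega K$ up to homotopy.
\end{lemma}
\begin{proof}
Cut $\gamma$ at the times $0=t_0<\dots<t_l=1$ at which the strictly increasing function $t\mapsto\ell_0(\gamma|_{[0,t]})+t(l\delta-\ell_0(\gamma))$ is a multiple of $\delta$.
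These times are continuous in $\gamma$, and each piece has $\ell_0<\delta$.
Along a piece, $\max(r,\delta)$ varies by less than $\delta$. A piece starting in $\{r>2\delta\}$ has $g_0$-length less than $\delta$.

Consider the map $\gamma\mapsto(\gamma(t_0),\dots,\gamma(t_{l-1}))\in M^l$.
Cover $M^l$ by $nl+1$ open sets, each of which is a disjoint union of open sets contained in products of $\delta$-balls.
It suffices to deform the loops lying over one such product, with centers $p_0,\dots,p_{l-1}$.

After inserting short geodesics, these loops are concatenations of paths from $p_i$ to $p_{i+1}$, where $p_l=p_0$.
If $r(p_i)\leq3\delta$, the $i$-th path lies in $U$.
Otherwise it has length less than $3\delta$, and we straighten it to the fixed geodesic from $p_i$ to $p_{i+1}$.
A maximal cyclic run of such fixed geodesics either is the whole loop or has both ends in $U$.
In either case it can be moved into $U$, because $M$ is simply connected and $U$ is connected.
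After a rotation we obtain loops in $U$ with a common base point.
\end{proof}

\begin{prop}\label{prop_shrink}
Let $v,w$ be as in Proposition \ref{prop_generators}.
Let $V_1\subset V$ be a graded subspace such that the ideal $I\subset B$ generated by $\overline V_1$ is closed under $d$ and contains $d\overline w$.
Let $T\colon B/I\to B$ be a homogeneous morphism in the derived category of differential $B$-modules.
If $T[\overline w^{\,k}]\neq0$ for infinitely many $k$, then \eqref{eq_gap} holds for the metric $(\chi+\epsilon)^2g_0$ with $\epsilon$ small.
\end{prop}
\begin{proof}
Choose $\alpha\in j_*\pi_\bullet(K)$ with $\langle v,\alpha\rangle\neq0$, and let $a_1,\dots,a_s$ be the variables in $dv$.
By \eqref{eq_pairing} the classes $\widehat\alpha_1\cdots\widehat\alpha_s\widehat\alpha^k$ are non-zero in $\Ho_\bullet(\Lambda M)$.
The class $\alpha$ is represented in the region $\chi=0$, so their critical values are at most $C+C\epsilon k$, with $C$ independent of $\epsilon\leq1$.
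Thus the left-hand side of \eqref{eq_gap} tends to $0$ with $\epsilon$.

We now bound the right-hand side from below, independently of $\epsilon$.
Let $\widetilde B\to B/I$ be a resolution by a commutative $B$-algebra which is semifree as a $B$-module, and represent $T$ by a $B$-linear map $\widetilde B\to B$.
For a space $Y$ over $\Lambda M$ put
$$\mathcal E(Y)=\Ho\big(A_{PL}(Y)\otimes_B\widetilde B\big).$$
This is a homotopy invariant ring-valued functor with Mayer--Vietoris sequences.
There are natural maps $\Ho^\bullet(Y)\to\mathcal E(Y)$, the unit, and $T\colon\mathcal E(Y)\to\Ho^\bullet(Y)$.
The usual cup length argument applies to $\mathcal E$: if $Y$ is covered by $N$ open sets on each of which a class vanishes, then its $N$-th power vanishes on $Y$.

Let $\xi=[\overline w]\in\Ho(B/I)=\mathcal E(\Lambda M)$.
Since $B/I$ is semifree over $\wedge V$, we have $\mathcal E(\Omega M)=\wedge\overline V/(\overline V_1)$.
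So the restriction of $\xi$ to $\Omega M$ is the image of $\overline w\in\Ho^\bullet(\Omega M)$ under the unit.
As $j$ does not carry $w$, the class $\overline w$ vanishes on $\Omega K$, and hence so does $\xi$.

By Lemma \ref{lem_cover}, $\xi^k$ vanishes on $\{\ell_0<l\delta\}$ for $k>nl$. The same is then true of $T[\overline w^{\,k}]$.
Length is at least $\ell_0$, so a homology class pairing non-trivially with $T[\overline w^{\,k}]$ has critical value at least $\delta\lfloor(k-1)/n\rfloor$.
Its degree is $k(|w|-1)$ plus a constant.
Hence the right-hand side of \eqref{eq_gap} is at least $\delta/(n(|w|-1))$.
\end{proof}

\subsection{Maps to an odd-dimensional sphere}

The remaining case needs an estimate with a sharp constant.
We use the compression theorem of Rourke and Sanderson \cite{RS}: if $Y\subset\R^D\times\R$ is a compact submanifold with a normal vector field and $\dim Y<D$, then the field can be made vertical by an isotopy of $Y$ and the field.
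The normal form obtained below is the geometric version of James's model of $\Omega\Sp^q$.

\begin{prop}\label{prop_sphere}
Let $3\leq q<n$ be odd, let $\psi\colon M\to\Sp^q$ be non-zero on $\Ho_q$, and let $\alpha\in\pi_{D+1}(M)$ with $D\geq q$.
There is a Riemannian metric on $M$ such that
\begin{enumerate}
\item $\crv(\widehat\alpha)<2D/(q-1)$ in $\Omega M$, and
\item $\crv(X)\geq2\deg(X)/(q-1)-C$ for all homogeneous $X\in\Ho_\bullet(\Lambda M)$ with $\psi_*X\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $Q=\D^{q-1}\times[-1,1]$ and $\Sp^q=Q/\partial Q$.
After a homotopy, $\psi$ is a smooth Pontryagin--Thom collapse of a tube $F\times Q\subset M$ that misses the base point.
By framed surgery we may assume that $F$ is connected.

Let $f$ be a bump on $Q$ which is $1$ on the sphere $Z_1=\{|u|=\frac12,\ s=0\}$ and $0$ on the axis $\{u=0\}$.
Then $f$ vanishes on a circle $Z_2\subset\mathrm{int}\,Q$ that links $Z_1$ once.
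Lemma \ref{lem_link} gives classes $\omega_k\in\Ho^\bullet(\Omega\Sp^q,\{\ell_f<2k\})$ with $\omega_k(x^k)=\pm1$.
Give $\Sp^q$ the metric $h=df^2+\epsilon h_0$ and $M$ the metric $\psi^*h+\epsilon g_0$, where $h_0,g_0$ are arbitrary.
By \eqref{eq_limit} the global mean frequency of $h$ is at most $(q-1)/2$.
As $\psi$ does not increase length, Theorem A gives (2) for every $\epsilon>0$.

For (1) we write $\ell_f$ also for the variation of $f\circ\psi$.
Represent $\alpha$ by a map $\R^D\times\R\to M$ which is constant near infinity and transverse to $F$. Then $\widehat\alpha$ is the family of images of the vertical lines.
The preimage $Y$ of $F$ is a framed submanifold of codimension $q$.
By the compression theorem we may assume that its last normal field is vertical.
Then $Y\to\R^D$ is a framed immersion of codimension $q-1$, which we make self-transverse.
By uniqueness of tubular neighborhoods we can further arrange that $\alpha^{-1}(F\times Q)$ is an arbitrarily thin tube $Y\times Q$, that $\alpha$ preserves the $Q$-coordinate on it, and that its $[-1,1]$-segments are vertical.

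Each vertical line now crosses the tube at most $k=\lfloor D/(q-1)\rfloor$ times, so $\ell_f\leq2k$ on the whole family.
If $k(q-1)<D$, this proves (1) for small $\epsilon$.

Suppose that $k(q-1)=D$ and put $\Omega'=\{\ell_f<2k-1\}\subset\Omega M$.
The lines with $k$ crossings form finitely many disjoint cubes $(\D^{q-1})^k$, whose coordinates $u_1,\dots,u_k$ are those of the successive crossings.
Outside the interiors of these cubes the family lies in $\Omega'$.
Over a cube, each loop is a concatenation of $k$ segments $\{(z_i,u_i)\}\times[-1,1]$ with $z_i\in F$ and of $k+1$ paths outside the interior of the tube.

The cube is contractible, $F$ is connected, and the complement of the tube is simply connected because $q\geq3$.
So any two families of this form are homotopic through families of this form. All of them map the boundary of the cube to $\Omega'$.
They therefore define one class $e\in\Ho_D(\Omega M,\Omega')$, and the image of $\widehat\alpha$ in this group is a multiple of $e$.

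Now $\psi_*e$ is the image of $\pm x^k$, so $\langle\psi^*\omega_k,e\rangle=\pm1$.
But $\langle\psi^*\omega_k,\widehat\alpha\rangle=0$, since $\pi_{D+1}(\Sp^q)$ is finite.
So the multiple is zero and $\widehat\alpha$ is represented in $\Omega'$.
This proves (1) for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_converse}]
Take $j$, $v$ and $w$ from Proposition \ref{prop_generators}.

In case (a) let $V_1$ be spanned by the variables $a_1,\dots,a_s$ occurring in $dw$, and let $T\colon B/I\to B$ be multiplication by $\overline a_1\cdots\overline a_s$.
The classes $T[\overline w^{\,k}]$ are non-zero on $\Omega M$, so Proposition \ref{prop_shrink} applies.

In case (b) let $V_1$ be spanned by $v,a_1,\dots,a_s$. The ideal $I$ is closed under $d$ and contains $d\overline w$.
We have $da_i=v\theta_i$, where $\theta_i$ involves only generators $a_l$ of degree less than $|a_i|$.
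Modulo $\overline v$, the element $d\overline a_i$ thus lies in the ideal generated by these $\overline a_l$. Hence $\overline a_1\cdots\overline a_s$ is a cocycle in $B/(\overline v)$.
Multiplication by it defines a morphism $B/I\to B/(\overline v)$.
Let $T$ be its composition with the connecting morphism of the exact sequence
$$0\to B\xrightarrow{\ \overline v\ }B\to B/(\overline v)\to0.$$
If $T[\overline w^{\,k}]\neq0$ for infinitely many $k$, Proposition \ref{prop_shrink} applies again.

Otherwise, for all large $k$ there is a cocycle in $B$ of the form $\overline a_1\cdots\overline a_s\,\overline w^{\,k}+\overline v\,\eta_k$.
Choose $\alpha\in\pi_{|w|}(M)$ with $\langle w,\alpha\rangle\neq0$ and put $X_k=\widehat\alpha_1\cdots\widehat\alpha_s\widehat\alpha^k$.
The class $\overline v\in\Ho^\bullet(\Omega M)$ is the suspension of $[v]$, hence primitive. It vanishes on each of the spheres $\widehat\alpha_i$ and $\widehat\alpha$ for degree reasons, and so it vanishes on their product.
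By \eqref{eq_pairing} we conclude that $X_k\neq0$ in $\Ho_\bullet(\Lambda M)$.

Put $q=|v|$. Since $q$ is odd, a non-zero multiple of $[v]$ is pulled back along a map $\psi\colon M\to\Sp^q$.
Take the metric of Proposition \ref{prop_sphere} for $\psi$ and $\alpha$, with $D=|w|-1$. Then
$$\limsup_{k\to\infty}\frac{\crv(X_k)}{\deg(X_k)}\leq\frac{\crv(\widehat\alpha)}{D}<\frac{2}{q-1}.$$
On the other hand the classes $\overline v^{\,k}\in\Ho^\bullet(\Lambda M)$ are non-zero and are pulled back from $\Lambda\Sp^q$.
So there are classes $X$ of arbitrarily large degree with $\psi_*X\neq0$. For these, $\crv(X)\geq2\deg(X)/(q-1)-C$.
This proves \eqref{eq_gap}.
\end{proof}

\end{document}
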